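\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\kbar}{{\overline{k}}}
\newcommand{\Xbar}{{\overline{X}}}
\newcommand{\calA}{{\mathcal A}}
\newcommand{\calN}{{\mathcal N}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calU}{{\mathcal U}}
\newcommand{\calW}{{\mathcal W}}
\newcommand{\calX}{{\mathcal X}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Fil}{Fil}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
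\newtheorem{Algorithm}[Theorem]{Algorithm}
\numberwithin{equation}{section}

\begin{document}

\title{Brauer-Manin obstructions with restricted ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Creutz and Srivastava proved that the Brauer-Manin obstruction attached to finite abelian torsors of a given type is detected by the classes unramified outside a computable finite set of primes. We prove this for every group of Brauer classes of finite exponent, transcendental classes included, and for the whole Brauer group when $\HH^1(X,\calO_X)=0$. We obtain an algorithm which decides, for any smooth projective variety $X$ over a number field and any $n$, whether $\Br(X)[n]$ obstructs the existence of rational points. If $\HH^1(X,\calO_X)=0$ and the Tate conjecture for divisors holds on $X$, as it does on every K3 surface, the full Brauer-Manin obstruction is decidable as well. Examples of genus $2$ show that our bound on the primes is optimal up to a factor of $4$, and that the main theorem does not extend to the whole Brauer group of every variety.
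\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth, projective and geometrically integral variety over a number field $k$. A subgroup $B\subset\Br(X)$ cuts out a set $X(\A_k)^B$ of adelic points containing $X(k)$, and we would like to decide whether this set is empty. If it is, a search through $B$ will eventually prove so. However, $B$ is often infinite modulo constants, and one needs to know when the search may stop.

Creutz and Srivastava \cite[Theorem 3.1]{CS} answered this for the group $\Br_\lambda(X)$ of algebraic classes coming from $\HH^1(k,M)$, where $\lambda:M\to\Pic(\Xbar)$ is a map from a finite Galois module. They give a computable finite set of primes $S$ such that $\Br_\lambda(X)$ and its unramified outside $S$ subgroup $\Br_{\lambda,S}(X)$ cut out sets with the same image in $\prod_{v\in S}X(k_v)$.

We extend their theorem to every subgroup of $\Br(X)$ of finite exponent modulo constants, and to all of $\Br(X)$ when $\HH^1(X,\calO_X)=0$ (Theorem~\ref{thm:main}). No finiteness of the transcendental Brauer group is assumed. Transcendental classes are not accessible to abelian descent, so in place of torsors and Poitou-Tate duality we work with residues along the fibers of an integral model.

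To make an algorithm of this, one must also list the unramified classes. We do so in Theorem~\ref{thm:alg}, which shows that emptiness of $X(\A_k)^{\Br(X)[n]}$ is decidable for all $X$ and all $n$. When $\HH^1(X,\calO_X)=0$ and $X$ satisfies the Tate conjecture for divisors, we also compute an $n$ with $X(\A_k)^{\Br(X)}=X(\A_k)^{\Br(X)[n]}$ (Theorem~\ref{thm:full}). In particular, the Brauer-Manin obstruction is unconditionally decidable for K3 surfaces of any degree, and for varieties of any dimension with $\HH^1(X,\calO_X)=\HH^2(X,\calO_X)=0$.

It is natural to ask whether Theorem~\ref{thm:main} holds with much smaller primes, or for the whole Brauer group of every variety. Both answers are negative. For torsors of genus $r$ over a curve, the theorem uses good primes of norm up to $4r^2$, and Proposition~\ref{prop:sharp} gives obstructions that are missed whenever one particular good prime of norm $r^2$ is left out. Proposition~\ref{prop:counter} gives a curve over $\Q$ for which the two images attached to the whole Brauer group differ, however large $S$ is. We do not settle whether emptiness of $X(\A_k)^{\Br(X)}$ is decidable when $\HH^1(X,\calO_X)\neq0$.

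\subsection{Comparison with other work}
The method of \cite{CS} is practical for hyperelliptic curves, and Bruin and Creutz \cite{BC} have extended it to two-cover obstructions on other curves. Our algorithms are not practical.

Kresch and Tschinkel computed the algebraic obstruction when $\Pic(\Xbar)$ is torsion free with given generators \cite{KT08}. For surfaces under the same hypothesis, they computed a set lying between $X(\A_k)^{\Br(X)}$ and $X(\A_k)^{\Br(X)[n]}$ \cite{KT11}. Theorem~\ref{thm:alg} has no hypothesis on the dimension or the Picard group. Hassett, Kresch and Tschinkel \cite{HKT} used the Kuga-Satake construction to treat the whole Brauer group of K3 surfaces of degree $2$, and of other degrees given an effective construction of the moduli space. Theorem~\ref{thm:full} uses the Tate conjecture only to know that a search terminates.

When $\Pic(\Xbar)$ is torsion free, Bright and Newton \cite[Theorem D]{BN}, following Colliot-Th\'el\`ene and Skorobogatov \cite{CTS13}, showed that all evaluation maps are constant outside an explicit finite set of primes. This essentially gives the case $h=1$ of Theorem~\ref{thm:main}(b), and we rely on their local results. The idea of prescribing evaluations by counting points on the coverings defined by residues comes from \cite{Harari} and \cite{Bright}. From \cite{PTvL} we take the idea of bounding an algebraic search by a topological computation. Artin neighborhoods are used to compute \'etale cohomology in \cite{MO}.

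\subsection{Outline of the paper}
Section~\ref{sec:notation} collects notation and facts on residues. The main theorem is proved in Section~\ref{sec:main}. Section~\ref{sec:alg} gives the algorithm for $\Br(X)[n]$, and Section~\ref{sec:full} treats the whole Brauer group. The two examples are in Section~\ref{sec:examples}.

\section{Notation}\label{sec:notation}

Throughout, $k$ is a number field and $S$ is a finite set of primes of $k$ containing the archimedean ones. A finite prime $v$ has residue field $\F_v$ of cardinality $q_v$ and characteristic $p_v$, and absolute ramification index $e_v$. We write $A[n]$ and $A\{\ell\}$ for the $n$-torsion and $\ell$-primary subgroups of an abelian group $A$. By class field theory, for any finite prime $v_0$,
\begin{equation}\label{eq:cft}
\Br(k)\simeq\bigoplus_{v\ne v_0}\Br(k_v)\,.
\end{equation}

The variety $X\subset\PP^N_k$ is smooth, projective and geometrically integral, of dimension $d\ge1$ and degree $\delta$. Its smooth one-dimensional linear sections have genus $g$. We write $\Xbar=X\times_k\kbar$, and $\Br_0(X)$ for the image of $\Br(k)$ in $\Br(X)$. A finite prime $v$ is \emph{good} if the closure of $X$ in $\PP^N_{\calO_v}$ is smooth over $\calO_v$; for a curve, any smooth proper model may be used instead. The special fiber $X_v$ is then geometrically integral, and we put $\Xbar_v=X_v\times\overline{\F}_v$.

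\begin{Definition}
A class $\calA\in\Br(X)$ is \emph{unramified at $v$} if $\calA(x)=0$ for all finite extensions $L/k_v$ and all $x\in X(L)$. For a subgroup $B\subset\Br(X)$, we let $B_S\subset B$ be the subgroup of classes unramified at every $v\notin S$.
\end{Definition}

Each class is unramified at almost all primes, since it spreads out to a proper model.

Let $\calN$ be a smooth $\calO_v$-scheme with geometrically integral fibers. We call the elements of Kato's subgroup $\operatorname{fil}_0\Br(\calN_{k_v})$ \emph{tame}. Constant classes and classes of order prime to $p_v$ are tame. A tame class $\calA$ has a residue $\partial_v\calA\in\HH^1(\calN_{\F_v},\Q/\Z)$. We identify $\HH^1(\F_v,\Q/\Z)$ with $\Q/\Z$ so that $\partial_v=\inv_v$ on constants. We use the following results.
\begin{enumerate}
\item[(R1)] If $\calA$ is tame and $x\in\calN(\calO_v)$ reduces to $\bar x$, then $\inv_v\calA(x)=(\partial_v\calA)(\bar x)$ \cite[Section 3]{BN}.
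\item[(R2)] A class vanishes on $\calN(\calO_L)$ for all finite $L/k_v$ if and only if it is tame with residue zero \cite[Theorem A(1)]{BN}.
\item[(R3)] If $\calN$ is proper, $\HH^0(\calN_{\F_v},\Omega^1)=0$ and $e_v<p_v-1$, then every class is tame \cite[Lemma 11.2]{BN}.
\end{enumerate}
If $X$ has a smooth projective model $\calX$ over $\calO_{k,S}$ and $n$ is invertible in $\calO_{k,S}$, then (R2) and purity \cite[Section 3.7]{CTS21} give
\begin{equation}\label{eq:purity}
\Br(X)[n]_S=\Br(\calX)[n]\,.
\end{equation}

In algorithms, $X$ is given by equations. We use the standard algorithms of commutative algebra and algebraic number theory, including effective spreading out. We also use that the first order theory of the valued field $k_v$, with constants from $k$, is decidable (Tarski, Ax-Kochen, Ershov; see \cite{PR}). Finally, we fix $\kbar\subset\C$. For a quasi-projective variety $U/\kbar$, semialgebraic triangulation computes a finite simplicial complex homotopy equivalent to $U(\C)$ \cite[Chapter 5]{BPR}.

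\section{Restricting the ramification of Brauer classes}\label{sec:main}

\begin{Theorem}\label{thm:main}
Let $B\subset\Br(X)$ be a subgroup containing $\Br_0(X)$. Assume one of the following.
\begin{enumerate}
\item[(a)] $nB\subset\Br_0(X)$ for some $n\ge2$. In this case let $h=\#\HH^1(\Xbar,\Z/n)$ and let $S_0$ be the set of primes dividing $n$.
\item[(b)] $\HH^1(X,\calO_X)=0$. In this case let $h=\#\HH^1(\Xbar,\Q/\Z)$ and let $S_0$ consist of the primes with $e_v\ge p_v-1$ and the good primes with $\HH^0(X_v,\Omega^1)\ne0$.
\end{enumerate}
Suppose that $S$ contains
\begin{itemize}
\item $S_0$ and all primes that are not good,
\item if $d\ge2$, all primes with $q_v\le\delta(\delta-1)^d$, and
\item all primes with
\begin{equation}\label{eq:bound}
\sqrt{q_v}+\frac1{\sqrt{q_v}}\le2\bigl(h(g-1)+1\bigr)\,.
\end{equation}
\end{itemize}
Then $X(\A_k)^B$ and $X(\A_k)^{B_S}$ have the same image in $\prod_{v\in S}X(k_v)$. In particular,
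\[
X(\A_k)^B=\emptyset\quad\Leftrightarrow\quad X(\A_k)^{B_S}=\emptyset\,.
\]
\end{Theorem}

The proof is given after two lemmas. First note that such an $S$ exists and is computable. The number $h$ is read off from $\HH_1(X(\C),\Z)$, and in case (b) this group is finite. In case (b) Hodge symmetry also gives $\HH^0(X,\Omega^1)=0$. So the good primes with $\HH^0(X_v,\Omega^1)\neq0$ lie in the support of the torsion of the finitely generated module $\HH^1(\calX,\Omega^1)$, where $\calX$ is the model over the good primes. Note also that $S_0$ contains a finite prime in both cases.

\begin{Lemma}\label{lem:tame}
Let $v\notin S$. Every element of $B$ is tame at $v$, and $R_v:=\partial_v(B)$ contains $\HH^1(\F_v,\Q/\Z)=\Q/\Z$ with index $h_v(B)\le h$.
\end{Lemma}

\begin{proof}
In case (a), the $p_v$-primary component of $\calA\in B$ is a multiple of $n\calA$, hence constant. So $\calA$ is tame. In case (b) we apply (R3). The constants give $\Q/\Z\subset R_v$, and the quotient embeds in $\HH^1(\Xbar_v,\Q/\Z)$. This group embeds in $\HH^1(\Xbar,\Q/\Z)$, because the specialization map $\pi_1(\Xbar)\to\pi_1(\Xbar_v)$ is surjective. In case (a) the quotient is moreover killed by $n$.
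\end{proof}

\begin{Lemma}\label{lem:points}
Let $v\notin S$ and let $\phi:R_v\to\Q/\Z$ be a homomorphism which is the identity on $\Q/\Z$. Then there is a point $x\in X(k_v)$ with $\inv_v\calA(x)=\phi(\partial_v\calA)$ for all $\calA\in B$. In particular, $X(k_v)\ne\emptyset$.
\end{Lemma}

\begin{proof}
We have $R_v=\ker(\phi)\oplus\Q/\Z$. So $\ker(\phi)$ has order $h_v(B)$ and injects into $\HH^1(\Xbar_v,\Q/\Z)$. It therefore defines a geometrically connected abelian \'etale covering $Z\to X_v$ of degree $h_v(B)$.

Ballico \cite{Ballico} proved that a smooth projective variety of degree $\delta$ and dimension $d$ over $\F_q$ has a transversal hyperplane over $\F_q$ if $q\ge\delta(\delta-1)^d$. Applying this $d-1$ times gives a smooth linear section $C\subset X_v$ which is a curve of genus $g$. Its preimage in $Z$ is smooth. It is also geometrically connected, since it is obtained by successively taking ample divisors in smooth varieties of dimension at least $2$. Its genus is $h_v(B)(g-1)+1$, which is either $0$ or at most $h(g-1)+1$. As \eqref{eq:bound} fails at $v$, the Weil bound gives $Z(\F_v)\ne\emptyset$.

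Let $\bar x\in X_v(\F_v)$ be the image of such a point. Evaluation at $\bar x$ kills $\ker(\phi)$ and is the identity on $\Q/\Z$, so it equals $\phi$. Lift $\bar x$ by Hensel's lemma and apply (R1). For the last statement, some $\phi$ exists because $\Q/\Z$ is injective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
One inclusion is clear. Let $(x_v)\in X(\A_k)^{B_S}$ and define
\[
\psi:B\to\Q/\Z\,,\qquad \psi(\calA)=-\sum_{v\in S}\inv_v\calA(x_v)\,.
\]
Then $\psi$ vanishes on $B_S$, which by (R2) is the kernel of $(\partial_v):B\to\bigoplus_{v\notin S}R_v$. Since $\Q/\Z$ is injective, there are homomorphisms $\phi_v:R_v\to\Q/\Z$ such that
\begin{equation}\label{eq:psi}
\psi(\calA)=\sum_{v\notin S}\phi_v(\partial_v\calA)\qquad\text{for all }\calA\in B\,.
\end{equation}
Fix a finite prime $v_0\in S$. Given $v\notin S$ and $t\in\Q/\Z$, apply \eqref{eq:psi} to the constant class with invariants $t$ at $v$, $-t$ at $v_0$ and $0$ elsewhere. This gives $\phi_v(t)=t$. So Lemma~\ref{lem:points} provides $x_v'\in X(k_v)$ with $\inv_v\calA(x'_v)=\phi_v(\partial_v\calA)$ for all $\calA\in B$. By \eqref{eq:psi}, the adelic point with components $x_v$ for $v\in S$ and $x'_v$ for $v\notin S$ is orthogonal to $B$.
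\end{proof}

\begin{Remark}\label{rmk:hv}\hfill
\begin{enumerate}
\item The proof allows $h$ in \eqref{eq:bound} to be replaced by $h_v(B)$, prime by prime. For the $n$-torsion classes on a curve with Jacobian $J$, this replaces $n^{2g}$ by a number which is at most $\#J(\F_v)[n]$.
\item Let $Y\to X$ be a torsor of type $\lambda$ under a finite abelian group scheme $G$, with Cartier dual $M$. By \cite[Theorem 4.1.1]{Sko}, $B=\Br_\lambda(X)$ consists of the classes $b+\alpha\cup[Y]$ with $b\in\Br(k)$ and $\alpha\in\HH^1(k,M)$. The group $\Br_{\lambda,S}(X)$ of \cite{CS} is obtained by requiring $\alpha$ to annihilate the unramified subgroup of $\HH^1(k_v,G)$ for all $v\notin S$. Suppose $\lambda$ is injective, $S$ is as in case (a) with $n=\#G$, and the torsor spreads out over $\calO_{k,S}$. For $v\notin S$, the point count in Lemma~\ref{lem:points} shows that every unramified twist of $Y_{k_v}$ has a point. So every unramified class is the fiber of $Y$ over some point of $X(k_v)$, and $B_S\subset\Br_{\lambda,S}(X)\subset B$. We thus recover \cite[Theorem 3.1]{CS} in this case.
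\end{enumerate}
\end{Remark}

\section{The algorithm}\label{sec:alg}

Fix $n\ge2$. Let $S$ be as in Theorem~\ref{thm:main}(a), and let $\calX$ be the smooth projective model of $X$ over $\calO_{k,S}$.

\begin{Theorem}\label{thm:alg}
The group $\Br(X)[n]_S$ is finite, and the sets it and $\Br(X)[n]$ cut out in $X(\A_k)$ have the same image in $\prod_{v\in S}X(k_v)$. There is an algorithm which, given $k$, $X$ and $n$, lists central simple $k(X)$-algebras representing the elements of $\Br(X)[n]_S$ and decides whether $X(\A_k)^{\Br(X)[n]}$ is empty.
\end{Theorem}

The main task is to find one finite Galois group whose cohomology accounts for all of $\Br(X)[n]_S$.

\begin{Lemma}\label{lem:covers}\hfill
\begin{enumerate}
\item Given a smooth connected affine variety $U/\kbar$ and $m\ge1$, one can compute a connected finite \'etale covering $U^{(m)}\to U$ dominating all connected \'etale coverings of degree at most $m$.
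\item One can compute a dense affine open $U\subset\Xbar$ and an integer $m$ such that the map $\HH^2(U,\mu_n)\to\HH^2(U^{(m)},\mu_n)$ is zero.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) A triangulation gives a finite presentation of $\pi_1(U(\C))$, and hence the number of isomorphism classes of connected coverings of degree at most $m$. By the Riemann existence theorem, this is also the number of such \'etale coverings of $U$. Enumerate finite \'etale coverings of $U$ until that many have been found; connectedness and isomorphism are tested by factoring polynomials over function fields. Then take a component of their fiber product.

(2) Search through the dense affine opens $U$ and the connected finite coverings of a finite complex homotopy equivalent to $U(\C)$. Stop when a covering induces zero on $\HH^2(-,\Z/n)$, and let $m$ be its degree. The comparison theorem shows that $(U,m)$ is as required. The search ends because $\Xbar$ contains an Artin good neighborhood, and on such a neighborhood every class in the finite group $\HH^2(U(\C),\Z/n)$ dies on a finite covering \cite[Expos\'e XI, \S\S3--4]{SGA4}.
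\end{proof}

Note that the map $\HH^1(U,\mu_n)\to\HH^1(U^{(n)},\mu_n)$ is always zero.

\begin{Lemma}\label{lem:field}
One can compute a finite Galois extension $F/k(X)$ containing $\mu_n$ such that $\Br(X)[n]_S$ lies in the image of $\HH^2(\Gal(F/k(X)),\mu_n)\to\Br(k(X))$.
\end{Lemma}

\begin{proof}
By \eqref{eq:purity} and the Kummer sequence, each $\calA\in\Br(X)[n]_S$ lifts to some $\alpha\in\HH^2(\calX,\mu_n)$. We make three constructions, none of which depends on $\alpha$. We write $\Fil^i$ for the filtration given by a Hochschild-Serre spectral sequence.

\emph{A variety on which $\alpha$ vanishes.} Take $U$ and $m$ from Lemma~\ref{lem:covers}(2), and put $\overline V=U^{(m)}$ and $\overline W=\overline V^{(n)}$. Choose a finite extension $K/k$ over which these descend to $W\to V\to X_K$ and over which $W$ has a point $w$. Consider the spectral sequences for $\kbar/K$. The class $\alpha_V$ dies on $\overline V$, so it lies in $\Fil^1\HH^2(V,\mu_n)$. The quotient $\Fil^1/\Fil^2$ embeds in $\HH^1(K,\HH^1(\overline V,\mu_n))$, which maps to zero in $\HH^1(K,\HH^1(\overline W,\mu_n))$. Hence $\alpha_W$ comes from $\HH^2(K,\mu_n)=\Br(K)[n]$. Restricting to $w$ shows that it comes from $\calA(x)$, where $x\in X(K)$ is the image of $w$. This class is locally trivial at all primes not above $S$. Choose a totally imaginary extension $K'/K$ whose local degrees at the finite primes above $S$ are divisible by $n$. Then $\alpha$ vanishes on $W_{K'}$.

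\emph{An integral model on which $\alpha$ vanishes.} Let $F_1$ be the Galois closure of $K'(W)/k(X)$, and let $K_1$ be the algebraic closure of $k$ in $F_1$. Compute a dense affine open $U_1\subset X$ whose normalization $W_1$ in $F_1$ is \'etale over $U_1$ and maps to $W_{K'}$. Then $W_1$ is geometrically integral over $K_1$ and $\alpha_{W_1}=0$. Compute $S_1\supset S$ such that
\begin{itemize}
\item $W_1\to U_1$ spreads out to a finite \'etale Galois covering $\calW\to\calU$, with $\calU$ open in $\calX\times\calO_{k,S_1}$,
\item $\calW$ is smooth with integral fibers over $\calO_{K_1,S_1}$ (using the effective Bertini-Noether theorem), and
\item $\calO_{K_1,S_1}$ is a principal ideal domain.
\end{itemize}
All vertical divisors on $\calW$ are principal, so $\Pic(\calW)=\Pic(W_1)$. Since $\calW$ is regular, $\Br(\calW)$ injects into $\Br(W_1)$. By the Kummer sequence $\HH^2(\calW,\mu_n)$ injects into $\HH^2(W_1,\mu_n)$, and so $\alpha_\calW=0$.

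\emph{A field which kills $\HH^1(\calW,\mu_n)$.} Descend $(W_1\times_{K_1}\kbar)^{(n)}$ to a covering $W_2$ defined over a finite extension $K_2/K_1$, with a point $w_2\in W_2(K_2)$. Compute $S_2\supset S_1$ such that the image of $w_2$ lies in $\calW(\calO_{K_2,S_2})$. The pullback to $W_2$ of any class in $\HH^1(\calW,\mu_n)$ is geometrically trivial, hence constant and equal to its value at $w_2$. This value lies in the subgroup of $K_2^\times/K_2^{\times n}$ of classes whose valuations outside $S_2$ are divisible by $n$. That subgroup is finite and computable. Adjoin $\mu_n$ and $n$th roots of its elements to $K_2(W_2)$, and let $F$ be the Galois closure of the result over $k(X)$. Then $\HH^1(\calW,\mu_n)\to\HH^1(F,\mu_n)$ is zero.

Now compare the spectral sequences for $\calW/\calU$ and $F/k(X)$. Since $\alpha_\calW=0$, we have $\alpha_\calU\in\Fil^1\HH^2(\calU,\mu_n)$. The map
\[
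\HH^1\bigl(\Gal(F_1/k(X)),\HH^1(\calW,\mu_n)\bigr)\to\HH^1\bigl(\Gal(F/k(X)),\HH^1(F,\mu_n)\bigr)
\]
is zero. So the image of $\alpha$ in $\HH^2(k(X),\mu_n)$ lies in $\Fil^2$, which is the image of $\HH^2(\Gal(F/k(X)),\mu_n)$.
\end{proof}

\begin{Algorithm}\label{alg}
The input is $k$, $X$ and $n\geq 2$.
\begin{enumerate}
\item Compute $S$ and $F$. List the crossed product algebras given by the finitely many $2$-cocycles of $\Gal(F/k(X))$ with values in $\mu_n$.
\item Keep those algebras $\calA_1,\dots,\calA_s$ whose classes lie in $\Br(X)[n]_S$.
\item For $v\in S$ compute the set $I_v=\{(\inv_v\calA_i(x))_i:x\in X(k_v)\}\subset(\frac1n\Z/\Z)^s$.
\item Return ``nonempty'' if $0\in\sum_{v\in S}I_v$, and ``empty'' otherwise.
\end{enumerate}
\end{Algorithm}

Steps (2) and (3) are carried out as follows.

\noindent{\bf Step (2):} Let $\calA$ be on the list, and let $U\subset X$ be a dense open on which it is an Azumaya algebra. We run two searches in parallel. The first looks for an affine open cover of $\calX$ and Azumaya algebras on its members, together with isomorphisms of matrix algebras showing that their generic fibers are Brauer equivalent to $\calA$. By purity and Gabber's theorem \cite[Sections 3.7 and 4.2]{CTS21}, it succeeds exactly when $\calA\in\Br(\calX)$.

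The second looks for a closed point $z\in U$ and a prime of $k(z)$, not above $S$, at which $\calA(z)$ does not split. It cannot succeed if $\calA\in\Br(\calX)$. Suppose $\calA\notin\Br(\calX)$. We claim that $\calA(x)\ne0$ for some $v\notin S$, some finite $L/k_v$ and some $x\in U(L)$. If $\calA\in\Br(X)$, this follows from \eqref{eq:purity}, since evaluation is locally constant and $U(L)$ is dense in $X(L)$. If $\calA\notin\Br(X)$, then $\calA$ takes a nonzero value on $U(k_v)$ for infinitely many $v$ by \cite[Th\'eor\`eme 2.1.1]{Harari}. This proves the claim. Points with algebraic coordinates are dense in $U(L)$, so the second search succeeds.

\noindent{\bf Step (3):} Passing to matrix algebras, we may assume that the $\calA_i$ are Azumaya algebras of a common degree $m$ divisible by $n$, free over a dense open $U\subset X$. As above, $I_v$ is already attained on $U(k_v)$. For each $t\in\inv_v(\Br(k_v)[n])$, choose a central simple $k$-algebra $D_t$ of degree $m$ with invariant $t$ at $v$. Then $(t_i)\in I_v$ if and only if there are a point $x\in U(k_v)$ and isomorphisms $\calA_i(x)\simeq D_{t_i}\otimes k_v$. This is a first order statement about $k_v$, hence decidable.

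\begin{proof}[Proof of Theorem~\ref{thm:alg}]
By Lemma~\ref{lem:field} the group $\Br(X)[n]_S$ is finite. Algorithm~\ref{alg} lists it and decides whether it cuts out the empty set, since $X(k_v)\ne\emptyset$ for $v\notin S$.

It remains to compare the two images. We apply Theorem~\ref{thm:main} to $B=\Br_0(X)+\Br(X)[n]$, and need only check that $B_S\subset\Br_0(X)+\Br(X)[n]_S$. Let $b+\calA\in B_S$, with $b\in\Br(k)$ and $n\calA=0$. Then $nb$ is unramified outside $S$, so $n\inv_v(b)=0$ for $v\notin S$. By \eqref{eq:cft} there is $b'\in\Br(k)[n]$ with the same invariants as $b$ outside $S$. Then $b'+\calA\in\Br(X)[n]_S$, as required.
\end{proof}

\section{The obstruction from the whole Brauer group}\label{sec:full}

In this section we assume $\HH^1(X,\calO_X)=0$. The \emph{Tate conjecture for divisors} on $X$ asserts that, for every $\ell$, the Galois invariants of $\HH^2(\Xbar,\Q_\ell(1))$ are spanned by divisor classes. It implies that the Galois invariants of $\Br(\Xbar)\{\ell\}$ are finite \cite[Section 16.1]{CTS21}. It holds for K3 surfaces \cite{Andre}, and by the Lefschetz $(1,1)$-theorem it holds when $\HH^2(X,\calO_X)=0$.

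\begin{Theorem}\label{thm:full}
There is an algorithm which takes as input a variety $X$ with $\HH^1(X,\calO_X)=0$ and, if it halts, returns an integer $n$ such that
\[
X(\A_k)^{\Br(X)}=X(\A_k)^{\Br(X)[n]}
\]
and decides whether this set is empty. It halts whenever $X$ satisfies the Tate conjecture for divisors.
\end{Theorem}

Let $h$ and $S$ be as in Theorem~\ref{thm:main}(b). We can test whether $X(k_v)$ is empty for some $v\in S$, in which case any $n$ will do. So assume $X(\A_k)\ne\emptyset$, and identify $\Br(k)$ with $\Br_0(X)$. By Lemma~\ref{lem:tame}, the residues of $h\calA$ outside $S$ are constant for every $\calA\in\Br(X)$. Hence \eqref{eq:cft} and (R2) give
\begin{equation}\label{eq:h}
h\Br(X)\subset\Br(k)+\Br(X)_S\,.
\end{equation}
We treat large and small primes $\ell$ separately. The large ones require no conjecture.

\begin{Lemma}\label{lem:large}
One can compute an integer $\ell_0$ such that $\Br(X)\{\ell\}$ is orthogonal to all of $X(\A_k)$ for every prime $\ell>\ell_0$.
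\end{Lemma}

\begin{proof}
Let $v\in S$ be finite. By the existence of weak N\'eron models \cite[Chapter 3]{BLR}, there are finitely many smooth affine schemes $\calN_i$ over the local ring of $\calO_k$ at $v$, with generic fibers open in $X$, such that $X(k_v)=\bigcup_i\calN_i(\calO_v)$. This equality is a first order statement, so such a family can be found by search. Call the nonempty fibers of the maps $\calN_i(\calO_v)\to\calN_i(\F_v)$ \emph{discs}. They form a finite open cover of $X(k_v)$. By (R1), every class of order prime to $p_v$ is constant on each disc.

There is a smooth, projective, geometrically integral curve $C\subset X$ over $k$ such that $C(k_v)$ meets every disc, for every finite $v\in S$. Indeed, for $d=1$ take $C=X$. For $d\ge2$ choose a point in each disc. By \cite{KA}, for each $v$ there is a smooth curve through the chosen points which is cut out on $X_{k_v}$ by $d-1$ forms of large degree, and the degrees may be taken independent of $v$. Weak approximation on the coefficients and the implicit function theorem now give $C$. The required property is decidable, so we can find $C$ by search. Fix a closed point $z\in C$.

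Let $J$ be the Jacobian of $C$. For finite $v\in S$, the group $J(k_v)$ has a pro-$p_v$ subgroup of index at most $c_v(1+\sqrt{q_v})^{2\dim J}$. Here $c_v$ is the order of the geometric component group of the N\'eron model, which is computed from a regular model of $C$ \cite[Section 9.6]{BLR}. Take $\ell_0$ larger than these bounds, the corresponding $p_v$, $h$ and $\deg z$.

Let $\ell>\ell_0$, $\calA\in\Br(X)\{\ell\}$ and $(x_v)\in X(\A_k)$. By \eqref{eq:h} we may assume that $\calA$ is unramified outside $S$. Moving within discs, we may assume that $x_v\in C(k_v)$ for finite $v\in S$. For such $v$, the class of $z-(\deg z)x_v$ lies in the $\ell$-divisible group $J(k_v)=\Pic^0(C_{k_v})$, so it pairs trivially with $\calA$. Thus
\[
(\deg z)\inv_v\calA(x_v)=\sum_{u\mid v}\inv_u\calA(z)\,,
\]
where $u$ runs over primes of $k(z)$. For $v\notin S$ both sides vanish, and the same is true for archimedean $v$ because $\ell$ is odd. Summing over $v$ and using reciprocity in $k(z)$ gives $(\deg z)\sum_v\inv_v\calA(x_v)=0$. Since $\ell\nmid\deg z$, the sum is zero.
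\end{proof}

Now enlarge $S$ to contain all primes above the primes $\ell\le\ell_0$. For such an $\ell$, put $N=\Br(X)_S\{\ell\}$ and $D=N\cap\Br(k)$. Thus $D$ consists of the $\ell$-primary constant classes with trivial invariants outside $S$. By \eqref{eq:cft}, it is a finite direct sum of copies of $\Q_\ell/\Z_\ell$ and, if $\ell=2$, of $\Z/2$. In particular $\ell D$ is divisible.

\begin{Lemma}\label{lem:small}
If $j\ge1$ satisfies
\begin{equation}\label{eq:stable}
N[\ell^{j+1}]\subset N[\ell^j]+D\,,
\end{equation}
then $\ell^jN\subset D$. If $X$ satisfies the Tate conjecture for divisors, then such a $j$ exists.
\end{Lemma}

\begin{proof}
The divisible group $\ell^jD$ is a direct summand of $\ell^jN$. By \eqref{eq:stable} it contains $\ell^j(N[\ell^{j+1}])=(\ell^jN)[\ell]$. So a complement is an $\ell$-primary group without $\ell$-torsion, and is zero.

The algebraic part of $\Br(X)/\Br(k)$ embeds in $\HH^1(k,\Pic(\Xbar))$, which has finite exponent because $\Pic(\Xbar)$ is finitely generated. The Tate conjecture therefore implies $\ell^aN\subset D$ for some $a$. Then $\ell^{a+1}N\subset\ell D=\ell^{a+1}D$, so $N=N[\ell^{a+1}]+D$.
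\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:full}]
Theorem~\ref{thm:alg} lists the finite groups $N[\ell^j]$. If \eqref{eq:stable} holds, it is witnessed by finitely many elements of $D$ and finitely many isomorphisms of central simple $k(X)$-algebras. For each $\ell\le\ell_0$, search for an integer $j_\ell\geq 1$ together with such a witness. By Lemma~\ref{lem:small} these searches end if the Tate conjecture holds. If they end, put $n=2h\prod_{\ell\le\ell_0}\ell^{j_\ell}$.

Let $\calA\in\Br(X)\{\ell\}$ with $\ell\le\ell_0$. By \eqref{eq:h} and Lemma~\ref{lem:small}, $n\calA\in2\Br(k)$. This group is divisible by \eqref{eq:cft}, so $\calA\in\Br(X)[n]+\Br(k)$. Together with Lemma~\ref{lem:large}, this proves the stated equality. Algorithm~\ref{alg} then decides emptiness.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{A large good prime that cannot be omitted}
Let $Y\to X$ be a geometrically connected abelian torsor of degree $r-1$ and type $\lambda$ over a curve of genus $2$. Then $Y$ has genus $r$. The classes in $B=\Br_\lambda(X)$ become constant on $Y$. So $h_v(B)\le r-1$ at each good prime $v\nmid r-1$ where the torsor spreads out, and by Remark~\ref{rmk:hv}(1) such a prime may be left out of $S$ once $q_v\ge4r^2$. This is also the bound that the Weil estimate gives in \cite[Theorem 3.1]{CS}. It is optimal up to the factor $4$, for both theorems.

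\begin{Proposition}\label{prop:sharp}
For every prime number $r\ge7$ there are a number field $k$, a torsor $Y\to X$ as above, and a prime $v$ with $q_v=r^2$ at which the torsor has good reduction, such that $X(\A_k)^B=\emptyset$, while
\[
X(\A_k)^{B_S}\ne\emptyset\quad\text{and}\quad X(\A_k)^{\Br_{\lambda,S}(X)}\ne\emptyset\qquad\text{for every $S$ with }v\notin S\,.
\]
\end{Proposition}

\begin{proof}
We first construct a pointless covering over $\F_q$, where $q=r^2$. By Deuring's theorem there is an elliptic curve $E_0:y^2=f_0(x)$ over $\F_r$, with $f_0$ a monic cubic, whose Frobenius $\sigma$ has trace $-2$. The isogeny $1+\sigma$ has degree $r-1$. Its kernel lies in $E_0(\F_q)$, and it maps $E_0(\F_q)$ into $E_0(\F_r)$. The quadratic twist of $E_0$ has $r-1>4$ points, so there is $a_0\in\F_r$ with $f_0(a_0)$ a nonsquare in $\F_r$. Let $c_0\in\F_q$ be a nonsquare, and let $X_0\to E_0$ be the double cover $z^2=c_0(x-a_0)$ over $\F_q$. It has genus $2$.

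At an affine point of $E_0(\F_r)$, the value of $x-a_0$ lies in $\F_r^\times\subset\F_q^{\times2}$. At the origin, $x-a_0$ has a double pole with square leading coefficient. Hence no point of $X_0(\F_q)$ lies above $E_0(\F_r)$. So the pullback $Y_0$ of $X_0$ along $1+\sigma$ has $Y_0(\F_q)=\emptyset$. It is geometrically connected, being a ramified double cover of $E_0$.

Next we lift this to a number field. Lift $E_0$ to an elliptic curve $E'/\Q$. The kernel of $1+\sigma$ lifts to a group $G$ of points over the unramified quadratic extension of $\Q_r$. Let $k$ be a number field dense in that extension and containing the coordinates of these points, and let $v$ be the induced prime. Write $E=E'/G$ as $y^2=f(x)$, with $f$ a monic cubic reducing to $f_0$ at $v$, in such a way that $\varphi:E'\to E$ reduces to $1+\sigma$. The $\varphi$-Selmer group $\Sigma\subset\Hom(\Gal(\kbar/k),G)$ is finite, so it is killed by a finite Galois extension $k_\Sigma/k$.

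By Hilbert's irreducibility theorem with weak approximation, there is $a\in k$ with $a\equiv a_0\pmod v$ such that the fiber of $x\circ\varphi$ over $a$ is the spectrum of a field $L$ linearly disjoint from $k_\Sigma$. So there is a point $Q\in E'(L)$ with $x(\varphi(Q))=a$. As $f_0(a_0)\neq0$, the prime $v$ is unramified in $L$. Let $T$ be the finite set of primes $w\ne v$ such that $w$ is archimedean, or $q_w\le4r^2$, or $w\mid r-1$, or $f$ or $a$ is not integral at $w$, or $f(a)\operatorname{disc}(f)$ is not a unit at $w$.

Each nonzero $\tau\in\Sigma$ remains nonzero over $L$. By Chebotarev's theorem we can choose primes $\mathfrak w_\tau$ of $L$, unramified of degree one over distinct primes $w_\tau\notin T\cup\{v\}$, such that $\tau$ is nonzero in $\HH^1(L_{\mathfrak w_\tau},G)=\HH^1(k_{w_\tau},G)$. By Dirichlet's theorem for ray classes there is $\gamma\in L^\times$ such that
\begin{itemize}
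\item $\gamma$ is a square at all primes above $T$,
\item $\gamma$ is a unit above $v$ and $c:=N_{L/k}(\gamma)$ reduces to $c_0$, and
\item $(\gamma)=\mathfrak w_0\prod_{\tau\ne0}\mathfrak w_\tau$, with $\mathfrak w_0$ unramified of degree one over a further prime $w_0$.
\end{itemize}
For the second condition we use that norms are surjective on units in unramified extensions. Let $X\to E$ be the double cover $z^2=c(x-a)$, and let $Y=X\times_EE'$. This is an $X$-torsor under $G$ which reduces to $Y_0\to X_0$ at $v$. So $Y(k_v)=\emptyset$, while $X(k_v)\ne\emptyset$ by the Weil bound.

The curve $Y$ has points at all $w\ne v$. For $w\in T$, $c$ is a square in $k_w$, and there are points above the origin of $E'$. For $w\mid c$, the field $L$ embeds in $k_w$, and there is a point above the branch point $Q$. At the remaining primes $Y$ has good reduction and $q_w>4r^2$.

By descent theory \cite[Theorem 6.1.2]{Sko}, $X(\A_k)^B$ is empty unless some twist $Y^\tau$ has an adelic point. Such a $\tau$ must lie in $\Sigma$, and must be nonzero since $Y(k_v)=\emptyset$. Let $w=w_\tau$, so that $c$ has valuation $1$ at $w$. If $P\in E(k_w)$ lifts to $X(k_w)$, then $P$ is affine and $x(P)-a$ is zero or has odd valuation. Negative valuations of $x$ on $E(k_w)$ are even, so $x(P)\equiv a$ and $P\equiv\pm\varphi(Q)\pmod w$. The kernel of reduction is divisible by $r-1$, so $P\in\varphi(E'(k_w))$. Thus the fiber of $Y$ over every point of $X(k_w)$ is trivial, whereas $\tau$ is nonzero at $w$. Hence $Y^\tau(k_w)=\emptyset$, and so $X(\A_k)^B=\emptyset$.

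Finally, choose any $x_v\in X(k_v)$, and for $w\ne v$ choose $x_w$ in the image of $Y(k_w)$. A class $\calA=b+\alpha\cup[Y]$ takes the value $b$ at each $x_w$ with $w\neq v$. Therefore
\[
\sum_w\inv_w\calA(x_w)=\inv_v\calA(x_v)-\inv_v(b)=\inv_v(\alpha\cup Y_{x_v})\,.
\]
Suppose $v\notin S$. If $\calA\in\Br_{\lambda,S}(X)$, the last expression vanishes because the fiber $Y_{x_v}$ is unramified. If $\calA\in B_S$, then $\calA(x_v)=0$. Moreover, $Y$ has points over the unramified extension of $k_v$ of degree $i$ for all large $i$. Evaluating $\calA$ at their images gives $i\inv_v(b)=0$ for all large $i$, so $\inv_v(b)=0$ and the middle expression vanishes.
\end{proof}

This example concerns the groups $\Br_\lambda(X)$. We do not know the best bound for the particular groups $\Br(X)[n]$.

\subsection{A curve for which no finite set of primes suffices}
The next example shows that hypotheses (a) and (b) of Theorem~\ref{thm:main} cannot both be dropped.

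\begin{Proposition}\label{prop:counter}
Let $C/\Q$ be the genus $2$ curve $y^2=2(x^6+1)$. For every finite set $S\supset\{2,3,\infty\}$, the images of $C(\A_\Q)^{\Br(C)}$ and $C(\A_\Q)^{\Br(C)_S}$ in $\prod_{v\in S}C(\Q_v)$ are different.
\end{Proposition}

\begin{proof}
The curve has the rational point $P_0=(1,2)$, and good reduction at all $p\geq5$. It has the two maps $f_1=(2x^2,2y)$ and $f_2=(2/x^2,2y/x^3)$ to $E:y^2=x^3+8$. They pull back the invariant differential to nonzero multiples of $x\,dx/y$ and $dx/y$. So they induce isogenies in both directions between $E^2$ and the Jacobian $J$ of $C$. The curve $E$ has conductor $576$, analytic rank $1$ and $E(\Q)\simeq\Z\times\Z/2$ \cite{Cremona}. Its Tate-Shafarevich group is therefore finite \cite{Kolyvagin}. Write $2E(\Q)=\Z R$.

A nonzero multiple of $R$ lies in an open subgroup $\prod\Z_p$ of $\prod E(\Q_p)$, where the products are over the finite $p\in S$. All its components are nonzero, so the closure of $\Z R$ is open. Hence the closure $H$ of $2J(\Q)$ in $\prod J(\Q_p)$ is open. Choose neighborhoods $U_p\subset C(\Q_p)$ of $P_0$ with $\prod(U_p-P_0)\subset H$.

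Take any $P_p\in U_p$ for the finite $p\in S$, and put $P_v=P_0$ for all other $v$. Given $\calA\in\Br(C)_S$ of order $m$, choose $D\in2J(\Q)$ congruent to $P_p-P_0$ modulo $mJ(\Q_p)$ for all finite $p\in S$. The class $\calA(D)$ is locally trivial at $\infty$ and outside $S$. So
\[
\sum_v\inv_v\calA(P_v)=\sum_v\inv_v\calA(P_0)+\sum_v\inv_v\calA(D)=0\,.
\]
Thus $(P_v)\in C(\A_\Q)^{\Br(C)_S}$. Suppose now that the two images agree. Then every point of $U_2\times U_3$ extends to a point of $C(\A_\Q)^{\Br(C)}$.

Let $f=(2f_1,2f_2):C\to E^2$. Finiteness of the Tate-Shafarevich group implies that $E(\A_\Q)^{\Br(E)}$ projects into the closure of $E(\Q)$ in $\prod_{p<\infty}E(\Q_p)$ \cite[Proposition 6.2.4]{Sko}. So for each $(P_v)\in C(\A_\Q)^{\Br(C)}$ there is $c\in\widehat\Z^2$ with $f(P_p)=cR$ for all $p$. The component $c_p\in\Z_p^2$ is determined by $P_p$, since $\log f(P_p)=c_p\log R$. As $f$ and $\log$ have finite fibers, $c_p$ takes infinitely many values on $U_p$, for $p=2,3$. Hence there are infinite sets $A_2\subset\Z_2^2$ and $A_3\subset\Z_3^2$ such that every element of $A_2\times A_3$ occurs as $(c_2,c_3)$.

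Let $I$ be the self-intersection number of $f_*[C]$. It is positive, because $f_*[C]$ is a translate of the pushforward of the theta divisor under an isogeny. Choose $s>I^2$ elements in each of $A_2$ and $A_3$. By Silverman's theorem on primitive divisors \cite{Silverman}, every sufficiently large integer is the order of $R$ modulo some prime of good reduction. So we can find $j$ and $p\geq5$ such that $R$ has order $6^j$ modulo $p$, and the chosen elements are distinct modulo $2^j$ and modulo $3^j$ respectively.

The reduction of $cR$ modulo $p$ depends only on $c_2\bmod2^j$ and $c_3\bmod3^j$. We obtain distinct points $\alpha_1,\dots,\alpha_s$ of $2$-power order and distinct points $\beta_1,\dots,\beta_s$ of $3$-power order in $E(\F_p)^2$, such that all sums $\alpha_i+\beta_l$ lie on the geometrically irreducible curve $W=f(C_{\F_p})$. Intersection numbers are preserved by specialization, so $0<W^2\le I$. The translates $W-\beta_l$ have $s>W^2$ points in common, so they all coincide. Thus $W$ is stable under $s$ translations. But these lie in the kernel of the polarization defined by $W$, which has degree $(W^2/2)^2<s$. This is a contradiction.
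\end{proof}

\end{document}
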